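\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
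\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The $P=C$ conjecture for del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a fine projective moduli space of stable one-dimensional sheaves on a del Pezzo surface. We prove that the perverse filtration and the Chern filtration on $H^*(M,\Q)$ coincide in all cohomological degrees. For $\PP^2$ this is the $P=C$ conjecture of Kononov, Lim, Moreira and Pi. In particular, the perverse filtration is multiplicative. We also prove that the associated graded ring is independent of the Euler characteristic and of the polarization, although the cohomology ring itself is not. The two main steps are a support theorem for the space of Hecke modifications, and a new tautological formula for the diagonal of $M$, obtained from Quot schemes on the dual of an anticanonical elliptic curve.
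\end{abstract}

\maketitle

\section{Introduction}

We work over $\mathbb C$, and cohomology has rational coefficients.

\subsection{Two filtrations}
Let $S$ be a del Pezzo surface with canonical class $K$ and a polarization $H$. Let $\beta\in\Pic(S)$ be nef and big, and let $\chi\in\Z$. Let $M=M^H_{\beta,\chi}$ be the moduli space of one-dimensional sheaves $F$ with $c_1(F)=\beta$ and $\chi(F)=\chi$ that are semistable for the slope $\chi(F)/(H\cdot c_1(F))$. We assume:
\begin{equation}\tag{$*$}
(\beta,\chi)\text{ is primitive in }\Pic(S)\oplus\Z,\text{ and all these semistable sheaves are stable.}
\end{equation}
This holds, for example, if $\gcd(H\cdot\beta,\chi)=1$. Then $M$ is smooth and projective, and there is a universal sheaf $\FF$ on $M\times S$ \cite[\S\S4.5--4.6]{HL}. Taking Fitting supports gives a morphism $\pi\colon M\to B:=|\beta|$. Put
\[
w=-K\cdot\beta,\quad g=\tfrac12(\beta^2-w)+1,\quad N=\dim B=g+w-1,\quad n=\dim M=\beta^2+1=2g+w-1 .
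\]

The \emph{perverse filtration} is
\[
P_kH^m(M)=\operatorname{Im}\Big(H^{m-N}\big(B,{}^{p}\tau_{\le k}(R\pi_*\Q[N])\big)\to H^m(M)\Big).
\]
The numbers $\dim\Gr^P_iH^{i+j}(M)$ are the refined BPS invariants of the Calabi--Yau threefold $\operatorname{Tot}(K)$. They determine its Gopakumar--Vafa invariants in all genera, as defined in \cite{MT}.

For $\gamma\in H^*(S)$ and $k\ge0$, define the \emph{tautological class}
\[
\tau_k(\gamma)=\int_S\gamma\cdot\big[\ch(\FF)\,e^{\delta}\big]_{k+1}\in H^*(M).
\]
Here $[\,\cdot\,]_{k+1}$ is the component in $H^{2k+2}(M\times S)$, and $\delta\in\Pic(M)_\Q$ is the unique class for which $\tau_1(K)=0$. We give $\tau_k(\gamma)$ \emph{weight} $k$. The \emph{Chern filtration} $C_kH^*(M)$ is the span of the monomials in these classes of total weight at most $k$.

In \cite{KLMP,PSSZ} the Chern character is twisted further, by a class from $H^2(S)$ and by a multiple of $\tau_0(\pt)$. This changes each $\tau_k(\gamma)$ by terms of smaller weight, so it gives the same filtration.

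\subsection{Previous results}
The spaces $M$ were first studied one at a time. For instance, Maican \cite{Mai} computed the Betti numbers for $S=\PP^1\times\PP^1$, $\beta=(2,4)$, $\chi=1$, motivated by Gopakumar--Vafa theory. Much is now known about the additive structure of $H^*(M)$. Bousseau \cite{Bou} gave an algorithm for the Betti numbers when $S=\PP^2$. Maulik--Shen \cite{MS1} and Yuan \cite{Y1} showed, for ample $\beta$, that the refined BPS invariants do not depend on $\chi$. Zhao \cite{Zh} recently proved the cohomological Gopakumar--Vafa/Pandharipande--Thomas correspondence for the plane and the quadric.

The interaction of the perverse filtration with the ring structure is the subject of the \emph{$P=C$ conjecture}, a Fano analogue of the $P=W$ conjecture. For $S=\PP^2$ and curves of degree $d$ prime to $\chi$, Kononov--Pi--Shen \cite{KPS} conjectured that $P_\bullet=C_\bullet$ on $H^{\le 2d-4}(M)$. Kononov--Lim--Moreira--Pi \cite[Conjecture 0.6]{KLMP} conjectured that it holds on all of $H^*(M)$, whose top degree is $2d^2+2$. The best previous results known to us are the following.
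\begin{itemize}
\item The full conjecture holds for $d\le5$, by explicit computation of the rings \cite{KLMP}.
\item Yuan \cite{Y2} proved it on $H^{\le4}$. Maulik--Shen--Yin \cite{MSY} proved $C_\bullet\subset P_\bullet$ on $H^{\le2d-4}$.
\item Pi--Shen--Si--Zhang \cite{PSSZ} proved equality on $H^{\le 2d-4}$, and in a similar range of low degrees for ample classes on any del Pezzo surface. They suggested that equality might hold in all degrees for all del Pezzo surfaces.
\end{itemize}
The ranges in \cite{MSY,PSSZ} are ranges in which reducible and non-reduced curves do not affect the cohomology.

\subsection{New results}

\begin{theorem}\label{thmA}
For every del Pezzo surface $S$, every nef and big class $\beta$, and every $(\chi,H)$ satisfying $(*)$,
\[
P_kH^*(M)=C_kH^*(M)\qquad\text{for all }k.
\]
\end{theorem}

Properties of either filtration now pass to the other.

\begin{corollary}\label{cor}
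\begin{enumerate}
\item The perverse filtration is multiplicative: $P_i\cdot P_j\subset P_{i+j}$. The bigraded ring $\Gr^PH^*(M)$ satisfies Poincar\'e duality and is generated by the classes $\tau_k(\gamma)\in\Gr^P_k$.
\item For an ample class $\xi$ on $M$, the maps $\xi^i\colon\Gr^C_{g-i}H^m(M)\to\Gr^C_{g+i}H^{m+2i}(M)$ are isomorphisms.
\item A tautological monomial of weight $k$ and cohomological degree greater than $2N+k$ is zero. In particular, all tautological integrals of weight less than $2g$ vanish.
\end{enumerate}
\end{corollary}

Here (2) is relative hard Lefschetz, and (3) holds because a perverse sheaf on $B$ has no cohomology above degree $N$.

Lim--Moreira--Pi \cite{LMP} showed that the ring $H^*(M)$ depends on $\chi$, already for $\PP^2$. This dependence disappears in the associated graded ring.

\begin{theorem}\label{thmB}
Let $(\chi,H)$ and $(\chi',H')$ both satisfy $(*)$. There is an isomorphism of bigraded rings
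\[
\Gr^PH^*(M^{H'}_{\beta,\chi'})\cong\Gr^PH^*(M^H_{\beta,\chi})
\]
that matches the generators $\tau_k(\gamma)$ and preserves integration. In particular, tautological integrals of weight $2g$ depend only on $(S,\beta)$.
\end{theorem}

For fine compactified Jacobians of reduced curves, an analogous independence statement is due to Bae--Maulik--Shen--Yin \cite{BMSY}. We do not treat moduli problems with strictly semistable sheaves.

\subsection{Method}
To prove $C_\bullet\subset P_\bullet$ (\S\S\ref{sec:dim}--\ref{sec:CP}), we use the space $Z=\PP(\FF)$ of quotients $F\to\cO_x$. It is smooth, and we show that its projection to the universal curve has full support. All tautological classes are obtained from powers of a single divisor class on $Z$, whose effect on the perverse filtration can then be tested on one smooth fibre. The idea of combining a reduction to line bundles with a support theorem comes from Maulik and Shen's proof of $P=W$ \cite{MS2}. Hecke modifications are also central to the proof in \cite{HMMS}.

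For Higgs bundles, the reverse inclusion follows from the curious hard Lefschetz theorem for the character variety. That tool is not available here. Instead we show that the diagonal of $M$ is a tautological class of weight at most $2g$ (\S\S\ref{sec:quot}--\ref{sec:diag}). The classical formula for the diagonal has weight $2g+w-1$. For Maican's space, for example, we must lower the weight from $17$ to $6$. To do so, we interpolate between $F\otimes K$ and $F$ in $w$ steps, using modifications along an anticanonical curve. The intermediate steps give Mumford-type relations, in the spirit of \cite{KLMP}. A suitable alternating sum over the steps lowers the weight by $w-1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stability and the diagonal}
For a sheaf $G$ of dimension at most one on $S$, put
\[
d(G)=\chi(G)-\frac{\chi}{H\cdot\beta}\,H\cdot c_1(G).
\]
This function is additive, and $d(G\otimes K^{-1})=d(G)-K\cdot c_1(G)$. If $F\in M$, then subsheaves of $F$ have $d\le0$ and quotients have $d\ge 0$. Equality holds only for $0$ and $F$.

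It follows that for $F^0,F\in M$ we have $\Ext^2(F^0,F)=\Hom(F,F^0\otimes K)^\vee=0$. Also $\Hom(F^0,F)$ is $\mathbb C$ if $F^0\cong F$, and is zero otherwise. Write $\FF^0$ and $\FF$ for the universal sheaves of the two factors of $M\times M$. For families, $\RHom$ denotes the relative Hom complex. Since $\chi(F^0,F)=-(n-1)$, the Porteous formula gives the classical expression for the diagonal \cite{ES,Be,Mar}:
\begin{equation}\label{eq:beauville}
[\Delta]=c_n\big(-\RHom(\FF^0,\FF)\big)\in H^{2n}(M\times M).
\end{equation}

\subsection{The universal sheaf}
A pure one-dimensional sheaf on a smooth surface has projective dimension one. So there is a resolution
\begin{equation}\label{eq:res}
0\to\mathcal A\to\mathcal B\to\FF\to0
\end{equation}
by vector bundles of equal rank. We have $c_1(\FF)=\beta+\eta$, where $\eta=\tau_0(\pt)$ is the pullback of the hyperplane class of $B$.

Let $D\in B$ be smooth. Then $M_D=\pi^{-1}(D)=\Pic^{\chi+g-1}(D)$, and $\FF$ restricts to a line bundle on $M_D\times D$. Let $\ell\in H^2(M_D)$ be its first Chern class on $M_D\times\{x\}$. For $\gamma\in H^2(S)$ we have $\tau_1(\gamma)|_{M_D}=(\gamma\cdot\beta)(\ell+\delta|_{M_D})$. Taking $\gamma=K$ gives
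\begin{equation}\label{eq:norm}
\ell+\delta|_{M_D}=0 .
\end{equation}

\subsection{Perverse filtrations}
Let $f\colon X\to Y$ be a morphism of smooth projective varieties, of pure relative dimension $g$. The decomposition theorem \cite{BBD} gives
\[
Rf_*\Q[\dim Y]\cong\bigoplus_{i=0}^{2g}\cP_i[-i],
\]
where the $\cP_i$ are semisimple perverse sheaves. Define $P_\bullet H^*(X)$ as for $\pi$. Then $\Gr_i^PH^*(X)$ is the cohomology of $\cP_i$, we have $1\in P_0$, and multiplication by classes from $Y$ preserves each $P_k$. By Verdier duality, the Poincar\'e pairing satisfies
\begin{equation}\label{eq:perp}
P_k^{\perp}=P_{2g-1-k}.
\end{equation}
A \emph{support} of $f$ is the support of a simple summand of some $\cP_i$. We say that $f$ has \emph{full support} if $Y$ is the only support.

\subsection{A standing assumption}
If $w=1$, the Hodge index theorem forces $K^2=1$ and $\beta=-K$. This elementary case is treated in \S\ref{sec:w1}. \emph{Until then we assume $w\ge2$.} Then $|\beta|$ is base point free \cite{Ha}. Hence the universal curve $\cD\subset B\times S$ is a projective bundle over $S$, and is smooth of dimension $N+1$. The general member of $B$ is a smooth connected curve of genus $g$.

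\section{A dimension estimate}\label{sec:dim}

The bound $\dim\pi^{-1}(D)\le g$ is due to Maulik--Shen \cite{MS1} in the toric case and to Yuan \cite{Y1} in general. We need a refinement that takes into account the number of generators of a sheaf at a point. The count in Lemma \ref{lem:dim} is modelled on Laumon's count for the nilpotent cone \cite{La}; compare also \cite{Y1}.

Let $Y$ be any smooth projective surface, and let $F$ be a pure one-dimensional sheaf on $Y$. At the generic point of an integral curve $\Gamma$, with uniformizer $t$, write $F$ as $\bigoplus_{i=1}^r\cO/t^{a_i}$ with all $a_i\ge1$. The Fitting support $D(F)$ has coefficient $\sum a_i$ along $\Gamma$. Let $R(F)$ be the divisor whose coefficient along $\Gamma$ is the generic length of $F\otimes F$, that is,
\begin{equation}\label{eq:R}
\sum_{i,j}\min(a_i,a_j)\ \ge\ \sum_i a_i+r(r-1).
\end{equation}

\begin{lemma}\label{lem:blow}
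Let $p\colon\widetilde Y\to Y$ be the blow-up of a point, with exceptional curve $e$. Then $p^*F$ is pure, $Rp_*p^*F=F$, and $D(p^*F)=p^*D(F)$. Moreover $R(p^*F)=p^*R(F)+\varepsilon e$ for some $\varepsilon\ge0$. In particular,
\[
K_{\widetilde Y}\cdot R(p^*F)=K_Y\cdot R(F)-\varepsilon .
\]
\end{lemma}

\begin{proof}
A two-term locally free resolution of $F$ pulls back to one of $p^*F$. This proves the first three claims. The divisor $R(F)$ is the largest one with $\operatorname{Fitt}_0(F\otimes F)\subset\cO(-R(F))$. Tensor products and Fitting ideals commute with pullback, so $R(p^*F)\ge p^*R(F)$. The two divisors agree away from $e$.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $\Sigma$ be a bounded constructible subset of the stack of pure one-dimensional sheaves on $Y$, on which $D(F)=D$ and $R(F)=R$ are constant. Then the dimension of $\Sigma$ as a stack is at most $\frac12(D^2+K_Y\cdot R)$.
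\end{lemma}

\begin{proof}
We may stratify $\Sigma$ freely. By Lemma \ref{lem:blow}, pullback to a blow-up is fully faithful, so it preserves the dimension of $\Sigma$. It does not increase the claimed bound. We may therefore assume that every component of $D$ is smooth. We argue by induction on the sum of the multiplicities of $D$, the case $D=0$ being trivial.

Choose a component $\Gamma$, and put $G=\ker(F\to F(\Gamma))$ and $F'=F/G$. Then $G$ is a vector bundle on $\Gamma$, of rank $r$ say, and $F'\subset F(\Gamma)$ is pure. Passing from $F$ to $F'$ lowers each $a_i$ along $\Gamma$ by one. Hence
\[
D(F')=D':=D-r\Gamma,\qquad R(F')=R-r^2\Gamma .
\]
After stratifying, $F\mapsto F'$ is a morphism of stacks. We bound its fibre over a fixed $F'$.

Put $T_i=\Tor_i^{\cO_Y}(F',\cO_\Gamma)$. Since $\Gamma$ is a smooth curve, adjunction gives $\Hom_Y(F',G)=\Hom_\Gamma(T_0,G)$ and an exact sequence
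\[
0\to\Ext^1_\Gamma(T_0,G)\to\Ext^1_Y(F',G)\to\Hom_\Gamma(T_1,G)\to0 .
\]
The image of the class of $F$ is the connecting map $T_1\to G$ of the Tor sequence. This map is injective, because $\Tor_1(G,\cO_\Gamma)\to\Tor_1(F,\cO_\Gamma)$ is an isomorphism by the definition of $G$.

The stack of injections $T_1\hookrightarrow G$, with $T_1$ fixed, is the stack of extensions of a varying sheaf $Q$ on $\Gamma$ by $T_1$. Its dimension is $-\chi_\Gamma(Q,Q)-\chi_\Gamma(Q,T_1)=-\chi_\Gamma(Q,G)$. For a given injection, the extensions $F$ form a stack of dimension $-\chi_\Gamma(T_0,G)$. So the fibre has dimension at most
\begin{align*}
-\chi_\Gamma(G,G)+\chi_\Gamma(T_1,G)-\chi_\Gamma(T_0,G)&=-\chi_\Gamma(G,G)-\chi_Y(F',G)\\
&=\tfrac12r^2(\Gamma^2+K_Y\cdot\Gamma)+r\,\Gamma\cdot D'.
\end{align*}
This is exactly the difference between the claimed bounds for $F$ and for $F'$.
\end{proof}

We return to the del Pezzo surface $S$. We write $\cO_x$ for the skyscraper sheaf at $x\in S$.

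\begin{proposition}\label{prop:dim}
Let $(D,x)\in\cD$ and $r\ge1$. The locus of $F\in\pi^{-1}(D)$ with $\dim(F\otimes\cO_x)=r$ has dimension at most $g-(r-1)$.
\end{proposition}

\begin{proof}
Let $p$ be the blow-up of $x$. Stratify the locus so that $R(F)$ and the integer $\varepsilon$ of Lemma \ref{lem:blow} are constant. Write $R(F)=D+R'$, where $R'\ge0$ by \eqref{eq:R}. Stable sheaves have one-dimensional automorphism groups. So Lemma \ref{lem:dim}, applied to the sheaves $p^*F$, bounds the dimension of a stratum in $M$ by
\[
1+\tfrac12\big(\beta^2+K\cdot R(F)-\varepsilon\big)=g-\tfrac12(-K\cdot R'+\varepsilon).
\]

At the generic point of $e$, the sheaf $p^*F$ has length $\mult_xD$ and has exactly $r$ cyclic summands. By \eqref{eq:R},
\[
\mult_xR'+\varepsilon\ge r(r-1).
\]
The system $|-2K|$ is ample and base point free. So it has a member through $x$ that shares no component with $R'$, and therefore $\mult_xR'\le-2K\cdot R'$. Since $\varepsilon\ge 0$, we get $-K\cdot R'+\varepsilon\ge r(r-1)/2$.

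The dimension is therefore at most $g-r(r-1)/4$. Finally, $\lceil r(r-1)/4\rceil\ge r-1$ for all $r\ge1$.
\end{proof}

\section{The space of Hecke modifications}\label{sec:hecke}

Let $Z=\PP(\FF)$ be the scheme of rank one quotients of $\FF$ over $M\times S$. Its points are the surjections $\phi\colon F\to\cO_x$, taken up to scalars. There is a commutative square
\[
\begin{array}{ccc}
Z&\xrightarrow{\ \rho\ }&M\\
{\scriptstyle f}\big\downarrow&&\big\downarrow{\scriptstyle\pi}\\
\cD&\xrightarrow{\ \pr\ }&B .
\end{array}
\]
Let $B^\circ\subset B$ be the locus of smooth curves. We use the superscript $\circ$ for restriction to $B^\circ$. Over $B^\circ$ the square is Cartesian.

\begin{lemma}\label{lem:Z}
The scheme $Z$ is smooth of dimension $n+1$. The morphisms $\pi$ and $f$ have pure relative dimension $g$, and $M$ and $Z$ are irreducible.
\end{lemma}

\begin{proof}
By \eqref{eq:res}, $Z$ is the zero scheme of $\mathcal A\to\cO(1)$ on $\PP(\mathcal B)$. So each component of $Z$ has dimension at least $n+1$.

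Let $F'=\ker\phi$, so that $d(F')=-1$. We claim that $\Ext^2(F,F')=\Hom(F',F\otimes K)^\vee$ vanishes. Let $G\neq0$ be the image of a map $F'\to F\otimes K$. The kernel is a proper subsheaf of $F$. Hence $d(G)\ge-1$, with equality only if $G\cong F'$. On the other hand $G\otimes K^{-1}\subset F$, so $d(G)\le K\cdot c_1(G)\le-1$. Thus $G\cong F'$ and $w=1$, a contradiction.

Consequently $\phi_*\colon\Ext^1(F,F)\to\Ext^1(F,\cO_x)$ is surjective. The tangent space $T$ to the fibre of $Z\to S$ fits into an exact sequence
\[
0\to\Hom(F,\cO_x)/\mathbb C\phi\to T\to\Ext^1(F,F)\xrightarrow{\phi_*}\Ext^1(F,\cO_x)\to0 .
\]
By \eqref{eq:res}, $\Hom(F,\cO_x)$ and $\Ext^1(F,\cO_x)$ have the same dimension. So $\dim T=n-1$, and the tangent space of $Z$ has dimension at most $n+1$. This proves the first assertion.

The fibre $f^{-1}(D,x)$ is a union of $\PP^{r-1}$-bundles over the loci of Proposition \ref{prop:dim}, and these loci cover $\pi^{-1}(D)$. So all fibres of $f$ and $\pi$ have dimension at most $g=n-N$, and hence pure dimension $g$. Every component of $Z$ or $M$ therefore dominates the base. The general fibres are irreducible, which proves the last assertion.
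\end{proof}

We use Ng\^o's support theorem in the following form; see \cite[\S7.2]{Ngo}, and \cite{dCRS,MS1} for the complex setting.

\smallskip
\noindent\textbf{Support theorem.}
\emph{Let $X\to Y$ be a projective morphism of smooth varieties, of pure relative dimension $g$. Let $J\to Y$ be a smooth commutative group scheme with connected $g$-dimensional fibres and polarizable Tate module, acting on $X$ over $Y$ with affine stabilizers. Let $W$ be a support, and let $\delta_W$ be the dimension of the affine part of $J$ at a general point of $W$. Then $\codim W\le\delta_W$. If equality holds, and the fibres of $X\to Y$ are irreducible over an open subset of $Y$ meeting $W$, then $W=Y$.}
\smallskip

The Tate module is polarizable whenever $J$ is quasi-projective over $Y$ \cite{AF}.

\begin{theorem}\label{thm:support}
The morphisms $f$ and $\pi$ have full support.
\end{theorem}

For $\pi$ and ample $\beta$ this is due to \cite{MS1,Y1}, and we follow their strategy.

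\begin{proof}
\emph{The group scheme.} Let $J\to B$ parametrize line bundles on the curves $D\in B$ that have degree zero on each component. Nef and big divisors are $1$-connected: $D'\cdot(D-D')>0$ for $0<D'<D$. In particular $h^0(\cO_D)=1$, so $J$ is smooth over $B$ with connected fibres of dimension $g$.

Choose a divisor $A$ such that $A_0=A-\frac12(K+\beta)$ is ample. For $L\in J_D$ and $0<D'\le D$ we have
\[
\chi(L(A)|_{D'})-A_0\cdot D'=\tfrac12D'\cdot(D-D').
\]
So $L(A)$ is $A_0$-stable. Hence $J$ is an open subscheme of a moduli space of stable sheaves, and is quasi-projective.

Tensoring with $L\in J_D$ preserves the Euler characteristic of every coherent $\cO_D$-module, so it preserves stability. Thus $J$ acts on $M$, and $\pr^*J$ acts on $Z$.

Write $D=\sum_{i=1}^km_i\Gamma_i$, and let $\widetilde\Gamma_i$ be the normalization of $\Gamma_i$, of genus $g_i$. The map $J_D\to\prod\Pic^0(\widetilde\Gamma_i)$ is surjective with affine kernel. Suppose $L\otimes F\cong F$. Pull back to $\widetilde\Gamma_i$, divide by torsion and take determinants. This shows that $L|_{\widetilde\Gamma_i}$ is killed by the rank of $F|_{\Gamma_i}$, which is positive. So the stabilizers of both actions are affine.

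\emph{A Severi inequality.} Let $W'\subset B$ be an irreducible closed subset with general member $D$ as above. Then $\delta_{W'}=g-\sum g_i$. Put $w_i=-K\cdot\Gamma_i\ge1$.

At a general point, the tangent space to a family of integral curves of constant geometric genus injects into the sections of the normal sheaf of $\widetilde\Gamma_i\to S$ modulo torsion \cite[\S3.B]{HM}. This is a line bundle of degree at most $2g_i-2+w_i$, so its space of sections has dimension at most $g_i-1+w_i$. Hence $\dim W'\le\sum(g_i-1+w_i)$. Since $N=g-1+\sum m_iw_i$, we obtain
\begin{equation}\label{eq:severi}
\codim_BW'\ \ge\ \delta_{W'}+(k-1)+\sum_i(m_i-1)w_i .
\end{equation}

\emph{Conclusion.} Let $W\subset\cD$ be a support of $f$, and put $W'=\pr(W)$. The support theorem gives
\[
\delta_{W'}=\delta_W\ge\codim_{\cD}W\ge\codim_BW' .
\]
By \eqref{eq:severi}, both inequalities are equalities, and the general member of $W'$ is integral. In particular $\dim W=\dim W'+1$. So $W$ meets the open set of pairs $(D,x)$ with $D$ integral and $x$ a smooth point of $D$. Over this set the fibres of $f$ are compactified Jacobians of integral locally planar curves, which are irreducible \cite{AIK}. Hence $W=\cD$. The same argument, with $W=W'$, applies to $\pi$.
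\end{proof}

\section{The inclusion $C\subset P$}\label{sec:CP}

\begin{theorem}\label{thm:CP}
We have $\tau_k(\gamma)\cdot P_iH^*(M)\subset P_{i+k}H^*(M)$ for all $i$, $k$ and $\gamma$. In particular $C_k\subset P_k$.
\end{theorem}

\begin{proof}
Write
\begin{equation}\label{eq:dec}
R\pi_*\Q[N]\cong\bigoplus_i\cP_i[-i],\qquad Rf_*\Q[N+1]\cong\bigoplus_i\cQ_i[-i],
\end{equation}
and give $H^*(Z)$ the perverse filtration of $f$.

The map $\rho^*$ is induced by a morphism $\pr^*R\pi_*\Q\to Rf_*\Q$. The fibres of $\pr$ have dimension one, so $\pr^*[1]$ is right exact for the perverse $t$-structure \cite[4.2.4]{BBD}. Therefore $\rho^*P_i\subset P_i$. By \eqref{eq:perp} for $M$ and for $Z$, the adjoint map also satisfies $\rho_*P_i\subset P_i$.

Put $z=c_1(\cO_Z(1))+\rho^*\delta$. Cup product with $z$ has components
\[
\cQ_i\to\cQ_j[i-j+2].
\]
These vanish for $j>i+2$, because perverse sheaves have no negative Ext groups. By \eqref{eq:norm}, $z$ restricts to zero on the fibres of $f$ over $\cD^\circ$. So the component $\cQ_i\to\cQ_{i+2}$ vanishes over $\cD^\circ$. By Theorem \ref{thm:support} it vanishes everywhere. Hence
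\begin{equation}\label{eq:z}
z\cdot P_iH^*(Z)\subset P_{i+1}H^*(Z).
\end{equation}

Let $s_k\in H^{2k+2}(M\times S)$ be the pushforward of $z^k$, and put $s_k(\gamma)=\int_S\gamma\, s_k$. For $\alpha\in H^*(M)$,
\begin{equation}\label{eq:sk}
s_k(\gamma)\cdot\alpha=\rho_*(\gamma\cdot z^k\cdot\rho^*\alpha).
\end{equation}
The class $\gamma$ on $Z$ is pulled back from $\cD$, so it preserves the filtration. Therefore $s_k(\gamma)P_i\subset P_{i+k}$.

Let $a_j$ and $b_j$ be the Chern roots of $\mathcal A$ and $\mathcal B$, each shifted by $\delta$. By Lemma \ref{lem:Z}, the class of $Z$ in $\PP(\mathcal B)$ is $\prod(z-a_j)$. The projective bundle formula gives
\[
1+\sum_{k\ge0}s_k=\prod_j\frac{1-a_j}{1-b_j}=\exp\Big(\sum_{k\ge0}k!\,\big[\ch(\FF)e^\delta\big]_{k+1}\Big).
\]
Take logarithms. A product $s_{k_1}\cdots s_{k_l}$ in $H^{2k+2}$ has $\sum k_j=k+1-l$. So
\begin{equation}\label{eq:taus}
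k!\,\tau_k(\gamma)=s_k(\gamma)+\Big(\text{a combination of products }\prod_j s_{k_j}(\gamma_j)\text{ with }\sum_j k_j<k\Big).
\end{equation}
This proves the first claim. The second follows because $1\in P_0$.
\end{proof}

\section{Quot schemes of an elliptic curve}\label{sec:quot}

This section is independent of the previous ones. Let $X$ be a smooth projective curve of genus one, with point class $\omega$. For a perfect complex $\cU$ on $Y\times X$, define $p_k(\cU),q_k(\cU)\in H^{2k}(Y)$ by
\[
\ch(\cU)=\sum_{k\ge0}\frac{p_k(\cU)}{k!}+\omega\sum_{k\ge0}\frac{q_k(\cU)}{k!}+\big(\text{terms in }H^*(Y)\otimes H^1(X)\big).
\]
Thus $p_0$ is the rank and $q_0$ is the degree on the fibres. Call $\cU$ \emph{even} if the terms involving $H^1(X)$ vanish.

Let $Y$ be smooth, and let $\VV$ be a vector bundle on $Y\times X$ of rank $w$ and fibre degree $0$. For $0\le r\le w$, let $\sigma_r\colon Q_r\to Y$ be the relative Quot scheme of subsheaves $U\subset V$ of rank $r$ and degree $0$ in the fibres $V$ of $\VV$. Let $\cU$ be the universal subsheaf.

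The morphism $\sigma_r$ is the base change of a projective morphism $\mathfrak Q_r\to\mathfrak{Bun}_{w,0}(X)$. Both stacks are smooth, the first because it is an open substack of the stack of short exact sequences on a curve. So refined Gysin pullback gives $Q_r$ a virtual class, of dimension $\dim Y$. It is the usual virtual class, with relative obstruction theory $\RHom(U,V/U)$. We write $\sigma_{r*}$ for pushforward against this class; it commutes with base change in $Y$. For $r=0$ and $r=w$ we have $Q_r=Y$, with its fundamental class.

\begin{proposition}\label{prop:quot}
Let $\mathsf m$ be a monomial in the classes $p_k(\cU)$, $k\ge0$, and $q_k(\cU)$, $k\ge1$, with exactly $s$ factors of type $p$. There is a polynomial $G_{\mathsf m}\in\Q[p_1,p_2,\dots,q_1,q_2,\dots]$, depending only on $\mathsf m$ and $w$, such that:
\begin{enumerate}
\item for every even $\VV$, we have $\sum_{r=0}^w(-1)^r\sigma_{r*}(\mathsf m)=G_{\mathsf m}\big(p_k(\VV),q_k(\VV)\big)$;
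\item every monomial of $G_{\mathsf m}$ has at least $w-s$ factors of type $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large integer $m$, and let $\Lambda$ be the quotient of $\Q[a_0,\dots,a_m,b_1,\dots,b_m]$ by all monomials of degree greater than $m$. Put $a(x)=\sum a_kx^k$ and $b(x)=\sum b_kx^k$, and
\[
\Theta(\VV)=\sum_{r=0}^w(-1)^r\sigma_{r*}\exp\Big(\sum_k a_kp_k(\cU)+\sum_k b_kq_k(\cU)\Big).
\]
Let $\Lambda_1=\Lambda[p_1,\dots,p_w,q_1,q_2,\dots]$, and let $\mathfrak a\subset\Lambda_1$ be the ideal generated by all $a_k$ and $q_k$. We will find $G\in\mathfrak a^w$ such that $\Theta(\VV)=G(p_k(\VV),q_k(\VV))$ for all even $\VV$. Taking coefficients of monomials in the $a_k$ and $b_k$ then proves the proposition.

\smallskip
\emph{Step 1: reduction to split bundles.}
The cohomology of $\mathfrak{Bun}_{w,0}(X)$ is generated by the K\"unneth components of the Chern classes of the universal bundle \cite{AB}. For even $\VV$, write $c_k(\VV)=u_k+v_k\omega$, where $v_1=0$. Then $\Theta(\VV)$, $p_k(\VV)$ and $q_k(\VV)$ are universal polynomials in $u_1,\dots,u_w,v_2,\dots,v_w$.

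Consider $V=\bigoplus_{i=1}^wL_i$, with line bundles $L_i$ of degrees $d_i$ and $\sum d_i=0$. Work equivariantly for the torus scaling the summands, with weights $z_1,\dots,z_w$. Then
\[
p_k(V)=\sum_iz_i^k,\qquad q_k(V)=\sum_id_iz_i^k,\qquad v_k=\sum_id_i\frac{\partial u_k}{\partial z_i},
\]
where $u_k$ is the $k$th elementary symmetric function of the $z_i$. The map $(z,d)\mapsto(u,v)$ from $\{\sum d_i=0\}$ to $\{v_1=0\}$ is dominant, and integer vectors $d$ are Zariski dense. So it suffices to find $G\in\mathfrak a^w$ that computes $\Theta(V)$ for all such $V$.

\smallskip
\emph{Step 2: localization.}
We apply virtual localization \cite{GP}, as in Marian--Oprea \cite{MO}. The fixed subsheaves are $U=\bigoplus_{i\in I}U_i$, where $|I|=r$ and $0\ne U_i\subset L_i$. The degrees $e_i$ of the $U_i$ satisfy $e_i\le d_i$ and $\sum_{i\in I}e_i=0$. The corresponding fixed component is $\prod_{i\in I}\Sym^{d_i-e_i}X$, and the fixed part of the obstruction theory is its tangent bundle.

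On $\Sym^lX$, let $h$ be the class of the locus of divisors containing a given point, and let $\vartheta$ be the theta class. We use the standard formulas of \cite[VIII.2]{ACGH}. In genus one they give $\vartheta^2=0$ and
\begin{equation}\label{eq:sym}
\int_{\Sym^lX}\big(A_1(h)+\vartheta A_2(h)\big)=[h^l]\big(A_1(h)+hA_2(h)\big)
\end{equation}
for power series $A_1$ and $A_2$. With $x_i=z_i-h_i$, they also give
\[
\sum_ka_kp_k(\cU)+\sum_kb_kq_k(\cU)=\sum_{i\in I}\big(a(x_i)+e_ib(x_i)-\vartheta_ib'(x_i)\big).
\]

The virtual normal bundle is
\[
\sum_{i\in I}\sum_{j\ne i}\RHom(U_i,L_j)-\sum_{i,j\in I,\ i\ne j}\RHom(U_i,U_j).
\]
By Serre duality, $\RHom(U_j,U_i)=-\RHom(U_i,U_j)^\vee$ in $K$-theory. So the Euler class of the second sum is
\[
\prod_{i<j}(-1)^{e_j-e_i}=(-1)^{(r-1)\sum e_i}=1 .
\]
The complex $\RHom(U_i,L_j)$ has Chern character $(d_j-e_i-\vartheta_i)\exp(z_j-x_i)$. Its inverse Euler class is therefore
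\[
(z_j-x_i)^{e_i-d_j}\Big(1+\frac{\vartheta_i}{z_j-x_i}\Big).
\]
Hence the contribution of a fixed component is a product over $i\in I$. Put
\[
W(x)=\exp(b(x))\prod_{j=1}^w(z_j-x),\qquad\varphi(x)=\exp(a(x))\prod_{j=1}^w(z_j-x)^{-d_j}.
\]
By \eqref{eq:sym}, with $x=z_i-h$, the $i$th factor of the contribution is
\[
\operatorname*{Res}_{h=0}\ \varphi\,W^{e_i}\Big(\sum_{j=1}^w\frac1{z_j-x}-b'(x)\Big)dh=\operatorname*{Res}_{x=z_i}\ \varphi\,W^{e_i}\,\frac{dW}{W}.
\]
This residue is zero if $e_i>d_i$, so we may drop the condition $e_i\le d_i$.

Let $\Lambda_2=\Lambda\otimes\Q(z_1,\dots,z_w)$. Let $\xi_i(y)\in\Lambda_2[[y]]$ be the solution of $W(\xi_i)=y$ with $\xi_i(0)=z_i$. The residue above is the coefficient of $y^{-e_i}$ in $\varphi(\xi_i(y))$. Summing over all $I$, with sign $(-1)^{|I|}$, and over all $(e_i)$ with sum zero, we get
\begin{equation}\label{eq:theta}
\Theta(V)=[y^0]\prod_{i=1}^w\big(1-\varphi(\xi_i(y))\big).
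\end{equation}

\smallskip
\emph{Step 3: expansion at infinity.}
The polynomial $W(x)$ is symmetric in the $z_j$, so it is defined over $\Lambda_1$, with $p_k$ standing for $\sum z_j^k$. Let $A$ be any $\Lambda_1$-algebra. Modulo the nilpotent ideal $(b_1,\dots,b_m)$, the polynomial $W$ has degree $w$ and leading coefficient $\pm1$. Filter by the powers of this ideal and compare leading terms. This shows that, with $y$ acting as $W(x)$, the elements $1,x,\dots,x^{w-1}$ form a basis of $A[x]$ over $A[y]$, and also a basis of $A((x^{-1}))$ over $A((y^{-1}))$.

First take $A=\Lambda_2$, with $p_k\mapsto p_k(V)$ and $q_k\mapsto q_k(V)$. The element $1-\varphi$ lies in $\Lambda_2[x,W^{-1}]$, which is free of rank $w$ over $\Lambda_2[y^{\pm1}]$. So its norm is a Laurent \emph{polynomial} in $y$. After extending scalars to $\Lambda_2((y))$, the algebra splits by the evaluations $x\mapsto\xi_i(y)$, since their Vandermonde determinant is invertible. Thus the norm is the product in \eqref{eq:theta}.

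We may equally compute the norm after extending scalars to $\Lambda_2((y^{-1}))$. The algebra becomes $\Lambda_2((x^{-1}))$. Since $\sum d_j=0$, in this ring we have
\begin{equation}\label{eq:phi}
\varphi=\exp\Big(a(x)+\sum_{k\ge1}\frac{q_k}{k\,x^k}\Big).
\end{equation}

Now take $A=\Lambda_1$ and use \eqref{eq:phi} as the definition of $\varphi$. Let $G\in\Lambda_1$ be the coefficient of $y^0$ in the determinant of multiplication by $1-\varphi$ on $\Lambda_1((x^{-1}))$ over $\Lambda_1((y^{-1}))$. We have just shown that $G$ specializes to $\Theta(V)$ for every split $V$. Over $\Lambda_1/\mathfrak a$ we have $\varphi=1$. So all entries of this $w\times w$ matrix have coefficients in $\mathfrak a$, and hence $G\in\mathfrak a^w$.
\end{proof}

\section{The diagonal and the inclusion $P\subset C$}\label{sec:diag}

\begin{theorem}\label{thm:diag}
The class of the diagonal lies in $\sum_{i+j=2g}C_iH^*(M)\otimes C_jH^*(M)$.
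\end{theorem}

\subsection{Restriction to an anticanonical curve}
Fix a smooth curve $\iota\colon E\hookrightarrow S$ in $|-K|$. It has genus one. Put
\[
\mu=\chi\,\frac{H\cdot E}{H\cdot\beta},\qquad\theta=\lceil\mu\rceil-1,\qquad X=\Pic^{-\theta}(E).
\]
Let $\Phi_0\colon D^b(E)\to D^b(X)$ be the Fourier--Mukai equivalence \cite{Mu} given by a Poincar\'e bundle normalized at a point of $E$. Put
\[
\Phi=\Phi_0\circ L\iota^*,\qquad\Psi=\iota_*\circ\Phi_0^{-1}.
\]
We use the same notation for families. Since $\iota^!(F\otimes K[1])=L\iota^*F$, there are two adjunctions
\begin{equation}\label{eq:adj}
\RHom(F,\Psi T)=\RHom(\Phi F,T),\qquad\RHom(\Psi T,F\otimes K[1])=\RHom(T,\Phi F).
\end{equation}
Tensoring $F$ with the resolution of $\cO_E$ gives a triangle
\begin{equation}\label{eq:tri}
F\otimes K\to F\to\Psi\Phi F\to F\otimes K[1].
\end{equation}
Its second and third maps correspond under \eqref{eq:adj} to the identity of $\Phi F$, up to sign.

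\begin{lemma}\label{lem:V}
The complex $\VV=\Phi\FF$ is an even vector bundle on $M\times X$, of rank $w$ and fibre degree $0$. Put $\tilde\tau_k(\gamma)=\int_S\gamma\ch_{k+1}(\FF)$. Then for $k\ge1$,
\begin{equation}\label{eq:pq}
p_k(\VV)=k!\,\big(\tilde\tau_k(E)-\theta\,\tilde\tau_{k-1}(\pt)\big),\qquad q_k(\VV)=-k!\,\tilde\tau_{k-1}(\pt).
\end{equation}
\end{lemma}

\begin{proof}
Let $F\in M$ and $L\in X$. A line bundle $G$ on $E$ has $d(G)=\deg G-\mu$.

A nonzero map $F|_E\to L^{-1}$ would give a quotient of $F$ with $d\le\theta-\mu<0$. So $H^1(E,F|_E\otimes L)=0$.

A nonzero map $L^{-1}\to\Tor_1(F,\cO_E)\subset F(-E)$ would give a subsheaf $L^{-1}(E)\subset F$ with $d=\theta+E^2-\mu\ge0$. By stability this subsheaf would equal $F$, and $d$ would be zero. This forces $E^2=1$ and $w=1$, which is excluded. So $H^0(E,\Tor_1(F,\cO_E)\otimes L)=0$.

Hence $R\Gamma(E,L\iota^*F\otimes L)$ is concentrated in degree $0$, and $\VV$ is a vector bundle.

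Let $\omega_E$ be the point class of $E$. The Poincar\'e bundle has Chern character $1-\theta\omega_E-\omega_E\omega$, plus a term in $H^1(E)\otimes H^1(X)$. Since $S$ has no odd cohomology,
\[
\ch(L\iota^*\FF)=\int_S\pt\cdot\ch(\FF)+\omega_E\int_SE\cdot\ch(\FF).
\]
The remaining claims follow from Grothendieck--Riemann--Roch.
\end{proof}

\subsection{Interpolating between $F\otimes K$ and $F$}
Form the Quot schemes $\sigma_r\colon Q_r\to M$ of $\VV$. A point of $Q_r$ consists of $F\in M$ and an exact sequence $0\to U\to V\to T\to0$ on $X$, where $V=\Phi F$. Define a perfect complex $F_U$ on $S$ by the triangle
\begin{equation}\label{eq:t1}
F_U\to F\to\Psi T\to F_U[1],
\end{equation}
whose middle map is the composite $F\to\Psi V\to\Psi T$. By \eqref{eq:tri} and the octahedral axiom, there is also a triangle
\begin{equation}\label{eq:t2}
F\otimes K\to F_U\to\Psi U\to F\otimes K[1].
\end{equation}
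Its last map corresponds under \eqref{eq:adj} to the inclusion $U\to V$, up to sign.

The same construction in families gives a perfect complex $\FF_{\cU}$ on $Q_r\times S$. On $M\times Q_r$ put
\[
\cK_r=\RHom(\FF^0,\FF_{\cU}),
\]
where the superscript $0$ refers to the first factor. Thus $\cK_0=\RHom(\FF^0,\FF\otimes K)$ and $\cK_w=\RHom(\FF^0,\FF)$. By \eqref{eq:t2} and \eqref{eq:adj}, in $K$-theory we have
\begin{equation}\label{eq:Kr}
\cK_r=\cK_0+\RHom_X(\VV^0,\cU).
\end{equation}
The last term has rank zero, so $\cK_r$ has rank $-(n-1)$.

\begin{lemma}\label{lem:van}
For $0<r<w$ we have $c_n(-\cK_r)=0$.
\end{lemma}

\begin{proof}
It suffices to show that $\RHom(F^0,F_U)$ is concentrated in degree $1$ at every point of $M\times Q_r$. Then $\cK_r[1]$ is a vector bundle of rank $n-1$.

Both $\RHom(F^0,F)$ and $\RHom(F^0,\Psi T)=\RHom_X(V^0,T)$ lie in degrees $0$ and $1$. By \eqref{eq:t1}, the complex $\RHom(F^0,F_U)$ lies in degrees $0,1,2$, and
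\[
\Hom(F^0,F_U)=\ker\big(\Hom(F^0,F)\to\Hom(V^0,T)\big).
\]
The group $\Hom(F^0,F)$ vanishes unless $F^0=F$. In that case its generator maps to the quotient map $V\to T$, which is nonzero because $r<w$. So $\Hom(F^0,F_U)=0$.

Next, $\Hom(\Psi U,F^0\otimes K)=\Ext^{-1}(U,V^0)=0$. By Serre duality and \eqref{eq:t2},
\[
\Ext^2(F^0,F_U)^\vee=\Hom(F_U,F^0\otimes K)=\ker\big(\Hom(F,F^0)\to\Hom(U,V^0)\big).
\]
Again only $F^0=F$ matters. Then the generator maps to the inclusion $U\to V$, up to sign, which is nonzero because $r>0$. So $\Ext^2(F^0,F_U)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diag}]
On $Q_r$ we have $p_0(\cU)=r$. By Lemma \ref{lem:van} and \eqref{eq:beauville},
\begin{equation}\label{eq:main}
(-1)^ww\,[\Delta]=\sum_{r=0}^w(-1)^r(\mathrm{id}\times\sigma_r)_*\big(p_0(\cU)\,c_n(-\cK_r)\big).
\end{equation}

Since $\VV^0$ is even, $\ch_k\RHom_X(\VV^0,\cU)$ is a universal linear combination of the products
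\[
q_i(\VV^0)\,p_j(\cU)\quad(i\ge1)\qquad\text{and}\qquad p_i(\VV^0)\,q_j(\cU)\quad(j\ge1),\qquad i+j=k .
\]
By \eqref{eq:Kr}, $c_n(-\cK_r)$ is a polynomial in these products and in the classes $\ch_k(\cK_0)$, with coefficients independent of $r$.

Consider a monomial of this polynomial with $s$ products of the first kind. It contains $s$ factors $q_i(\VV^0)$. After multiplication by $p_0(\cU)$, it has $s+1$ factors of type $p(\cU)$. By Proposition \ref{prop:quot}, its alternating pushforward is a sum of monomials with at least $w-s-1$ further factors $q_j(\VV)$.

Thus \eqref{eq:main} expresses $[\Delta]$ as a polynomial in the classes
\[
\ch_k(\cK_0),\quad p_k(\VV^0),\quad p_k(\VV),\quad q_k(\VV^0),\quad q_k(\VV)\ \in H^{2k}(M\times M),\qquad k\ge1,
\]
in which \emph{every monomial has at least $w-1$ factors of type $q$}. We may keep only the monomials of cohomological degree $2n$.

Give $\tilde\tau_k(\gamma)$ weight $k$, on either factor of $M\times M$. By \eqref{eq:pq}, $p_k$ has weight at most $k$, and $q_k$ has weight $k-1$. By Grothendieck--Riemann--Roch, $\ch_k(\cK_0)$ is a combination of the classes
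\[
\int_S\gamma\,\ch_{i+1}(\FF^0)\ch_{j+1}(\FF),\qquad i,j\ge0,\quad\gamma\in H^{2(k-i-j)}(S).
\]
So it has weight at most $k$. Therefore $[\Delta]$ is a polynomial in the $\tilde\tau_k(\gamma)$ of the two factors, of total weight at most $n-(w-1)=2g$.

It remains to normalize. The polynomial just constructed does not depend on the choice of the universal sheaf. So the identity stays true when $\ch(\FF)$ is replaced on both factors by $\ch(\FF)e^{t\delta}$, for any sufficiently divisible integer $t$. The identity is polynomial in $t$, so it holds for $t=1$. This replaces each $\tilde\tau_k(\gamma)$ by $\tau_k(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} for $w\ge2$]
Theorem \ref{thm:CP} gives $C_k\subset P_k$. By Theorem \ref{thm:diag}, we can write $[\Delta]=\sum_\nu x_\nu\otimes y_\nu$ with $x_\nu\in C_{2g-j_\nu}$ and $y_\nu\in C_{j_\nu}$. Let $\alpha\in P_k$. Then
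\[
\alpha=\sum_\nu\Big(\int_M\alpha\,x_\nu\Big)y_\nu .
\]
If $j_\nu>k$, then $x_\nu\in P_{2g-1-k}$, and the integral vanishes by \eqref{eq:perp}. Hence $\alpha\in C_k$.
\end{proof}

\section{Independence of the Euler characteristic}

\begin{proof}[Proof of Theorem \ref{thmB} for $w\ge2$]
We use primes for the objects attached to $(\chi',H')$. The point is that the action of the tautological classes on $\Gr^P$ is determined over $B^\circ$.

\smallskip
\emph{Step 1: an isogeny.}
Let $m$ be the divisibility of $\beta$. Since $\Pic(S)$ is unimodular, $\beta\cdot\Pic(S)=m\Z$. By $(*)$, both $\chi$ and $\chi'$ are units modulo $m$. So there are an odd integer $a>0$ and a class $L_0\in\Pic(S)$ with $a\chi+L_0\cdot\beta=\chi'$. Put $L_1=L_0+\frac{1-a}{2}(K+\beta)$. Then
\[
L\mapsto L^{\otimes a}\otimes\cO(L_1)|_D
\]
defines a morphism $u\colon M^\circ\to M'^\circ$ over $B^\circ$. On each fibre it is multiplication by $a$, up to translation. We also write $u$ for its base change $Z^\circ\to Z'^\circ$. Pullback by $u$ gives isomorphisms $R\pi'_*\Q\cong R\pi_*\Q$ over $B^\circ$ and $Rf'_*\Q\cong Rf_*\Q$ over $\cD^\circ$.

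Comparing universal line bundles gives $u^*z'=az+L_1+\rho^*\lambda$ on $Z^\circ$, for some $\lambda\in H^2(M^\circ)$. Multiply this equation by $K$ and apply $\rho_*$. We have
\[
\rho_*(Kz)=s_1(K)=\tau_1(K)+(K\cdot\beta)\eta=-w\eta,
\]
and the same formula holds for $z'$. Also $\rho_*(KL_1)=(K\cdot L_1)\eta$ and $\rho_*(K\rho^*\lambda)=-w\lambda$. So $\lambda$ is a multiple of $\eta$, and
\begin{equation}\label{eq:uz}
u^*z'=az+(\text{a class pulled back from }\cD^\circ).
\end{equation}

\smallskip
\emph{Step 2: the linear isomorphism.}
By Theorem \ref{thm:support}, the sheaves $\cP_i$ and $\cQ_i$ of \eqref{eq:dec} are the intermediate extensions of the local systems $R^i\pi_*\Q$ on $B^\circ$ and $R^if_*\Q$ on $\cD^\circ$. So the maps $a^{-i}u^*$ extend uniquely to isomorphisms
\[
\psi_i\colon\cP'_i\to\cP_i,\qquad\psi_i\colon\cQ'_i\to\cQ_i .
\]
They induce a bigraded linear isomorphism $\psi\colon\Gr^PH^*(M')\to\Gr^PH^*(M)$, and similarly for $Z$. We have $\psi(1)=1$. Since $u$ has degree $a^{2g}$, the map $\psi_{2g}$ is the identity of the constant sheaf. So $\psi$ preserves integration.

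\smallskip
\emph{Step 3: compatibility with the operators in \eqref{eq:sk}.}
Multiplication by a class from $\cD$ clearly commutes with $\psi$.

On $\Gr_i^P$, the map $\rho^*$ is induced by a morphism $\pr^*\cP_i[1]\to\cQ_i$. Its source lies in ${}^pD^{\le0}$, and its target has no nonzero subobject supported outside $\cD^\circ$. So such a morphism is determined by its restriction to $\cD^\circ$. There it is the base change isomorphism, which commutes with $\psi_i$. Dually, $\rho_*$ is induced by a morphism $\cQ_i\to\pr^!\cP_i[-1]$, which is also determined over $\cD^\circ$ and commutes with $\psi_i$.

By the proof of \eqref{eq:z}, the map $z\colon\Gr_i^PH^*(Z)\to\Gr_{i+1}^PH^*(Z)$ is induced by the leading component
\[
\zeta_i\in\Ext^1(\cQ_i,\cQ_{i+1})
\]
of cup product with $z$. Two decompositions \eqref{eq:dec} inducing the identity on perverse cohomology differ by a unipotent triangular automorphism. So $\zeta_i$ does not depend on the decomposition. The same is true over $\cD^\circ$. A class from the base acts diagonally, so it does not affect this component. Therefore \eqref{eq:uz} gives $u^*\zeta'_i=a\,\zeta_iu^*$ over $\cD^\circ$, that is,
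\begin{equation}\label{eq:zeta}
\psi_{i+1}\zeta_i'=\zeta_i\psi_i .
\end{equation}

The restriction map $\Ext^1_{\cD}(\cQ'_i,\cQ_{i+1})\to\Ext^1_{\cD^\circ}(\cQ'_i,\cQ_{i+1})$ is injective. Indeed, an extension of $\cQ'_i$ by $\cQ_{i+1}$ has no composition factor supported outside $\cD^\circ$. It is therefore the intermediate extension of its restriction, and it splits if its restriction splits. So \eqref{eq:zeta} holds on all of $\cD$.

\smallskip
\emph{Step 4: conclusion.}
By Step 3 and \eqref{eq:sk}, $\psi$ intertwines the operators $s'_k(\gamma)$ and $s_k(\gamma)$ from $\Gr_i^P$ to $\Gr^P_{i+k}$. By \eqref{eq:taus}, these operators are $k!\,\tau'_k(\gamma)$ and $k!\,\tau_k(\gamma)$. Since $\psi(1)=1$, the map $\psi$ sends each monomial in the $\tau'_k(\gamma)$ to the same monomial in the $\tau_k(\gamma)$. By Theorem \ref{thmA}, these monomials span the two graded rings. Hence $\psi$ is a ring isomorphism.
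\end{proof}

\section{The case $w=1$}\label{sec:w1}

Here $K^2=1$, $\beta=-K$, $g=1$ and $n=2$. All members of the pencil $B$ are integral, and $\pi$ is a genus one fibration of a smooth surface.

We have $C_0=\Q[\eta]\subset P_0$ and $P_2=H^*(M)$. The $\Q[\eta]$-module $C_1$ is spanned by $1$, by the classes $\tau_1(\gamma)$ with $\gamma\in H^2(S)$, and by $\tau_1(\pt)$. By \eqref{eq:norm}, the classes $\tau_1(\gamma)\in H^2(M)$ vanish on a general fibre, so they lie in $P_1$ \cite{dCM}. For general $x\in S$, the sheaf $\FF|_{M\times\{x\}}$ is a line bundle of class $\ell$ on a smooth fibre, which has trivial normal bundle. So $\tau_1(\pt)=0$, again by \eqref{eq:norm}. Thus $C_\bullet\subset P_\bullet$.

Since $n=2g$, Theorem \ref{thm:diag} follows directly from \eqref{eq:beauville}, by the weight count and the normalization argument at the end of its proof. The inclusion $P_\bullet\subset C_\bullet$ then follows as before. This proves Theorem \ref{thmA}.

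Finally, $M$ does not depend on $H$, and tensoring with powers of $K$ identifies the spaces for different $\chi$. This changes $\tau_k(\gamma)$ only by terms of smaller weight, which proves Theorem \ref{thmB}. \qed

\end{document}
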